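\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title[Fast spreading and the Navier--Stokes equations]{Fast spreading by Couette flow prevents blow-up in the three-dimensional Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a strong Couette flow $(Ax_2,0,0)$ on $\rr^3$ prevents singularity formation in the incompressible Navier--Stokes equations. Smooth localized perturbations and forces of size up to $A^{1/3}/\log A$ generate global smooth solutions that return to the Couette flow. In particular, arbitrarily large data are allowed once $A$ is large. Equivalently, Couette flow on $\rr^3$ is stable under localized perturbations of size $\mathrm{Re}^{-2/3}/\log \mathrm{Re}$, far above the threshold $\mathrm{Re}^{-1}$ of the streamwise periodic theory. The result extends to the Patlak--Keller--Segel--Navier--Stokes system, with no smallness of either the mass or the velocity.
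\end{abstract}

\maketitle

\section{Introduction and Main Results}

This paper concerns a three-dimensional viscous fluid that is sheared at a rate $A\gg1$. Its velocity $U$ and the density $n$ of cells suspended in it solve
\begin{equation}\label{system}
\begin{aligned}
\pa_tU+U\cdot\na U+\na P&=\Delta U+ng+f,\qquad \na\cdot U=0,\\
\pa_tn+U\cdot\na n&=\Delta n-\na\cdot(n\na(-\Delta)^{-1}n)
\end{aligned}
\end{equation}
on $\rr^3$. Here $g\in\rr^3$ is a constant buoyancy vector, $f$ is an external force, and
\[
U=Ax_2e_1+u
\]
is a localized perturbation of the Couette flow. We ask whether a large $A$ can rule out singularities when neither $u$ nor $n$ is small.

For the cell density alone, carried by a prescribed flow, this was answered by He, Tadmor, and Zlato\v s \cite{HTZ}. They showed that on unbounded domains, strong hyperbolic and shear flows stretch the density before it can aggregate, and they named this the \emph{fast spreading scenario}. Unboundedness is essential. Their shear flows prevent blow-up at every mass on $\rr\times\TT^2$, while on $\TT^3$, where the streamlines close up, the mass has to be restricted \cite{BH}.

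We show here that fast spreading also defeats the Navier--Stokes nonlinearity. It does so by neutralizing the lift-up effect, which confines the streamwise periodic theory to small $u$. We consider first the fluid alone, and then the coupled system.

Data will be measured in the norm
\[
\|\psi\|_*:=\sup_{k\in\rr^3}\jb{k}^7|\wh\psi(k)|\lesssim\|\psi\|_{W^{7,1}},\qquad \jb{k}:=(1+|k|^2)^{1/2}.
\]
We assume throughout that $u_0$ and $n_0$ belong to the Schwartz class $\mathcal S(\rr^3)$, that $\na\cdot u_0=0$, and that $f\in C^\infty([0,\infty);\mathcal S(\rr^3))$. The pressure is always the one with $\na P\in L^2(\rr^3)$.

\subsection{The Navier--Stokes Equations}
When $n\equiv0$, the perturbation solves
\begin{equation}\label{NS}
\pa_tu+Ax_2\pa_1u+Au_2e_1+u\cdot\na u+\na P=\Delta u+f,\qquad\na\cdot u=0,\qquad u(0)=u_0.
\end{equation}
For $A=0$, smooth compactly supported forces can produce singularities in finite time; see \cite[Corollary 1.3]{LR} and the references there. Fast rigid rotation is known to restore global regularity for large data, through oscillation and dispersion \cite{BMN,CDGG}.

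Shear is different, because the term $Au_2e_1$ converts $u_2$ into a streamwise velocity that can be $A$ times larger. This is the \emph{lift-up effect} \cite{EP}. Its consequences are usually stated in units where the shear rate is $1$ and the viscosity is $\nu=\mathrm{Re}^{-1}=A^{-1}$, so that the perturbation is $\nu u$. The \emph{transition threshold problem} \cite{TTRD} asks for the least $\gamma$ such that perturbations of size $\nu^\gamma$ are stable.

On $\TT\times\rr\times\TT$, Bedrossian, Germain, and Masmoudi proved stability for $\gamma>3/2$ in Sobolev spaces \cite{BGM17} and for $\gamma=1$ in Gevrey classes \cite{BGM20}. Wei and Zhang reached $\gamma=1$ in $H^2$ \cite{WZ}, and Chen, Wei, and Zhang did so in a channel with walls \cite{CWZ}. Gevrey data of size almost $\nu^{2/3}$ were followed in \cite{BGM22}, but only for a finite time, during which lift-up can build streaks comparable to the background flow. In the variables of \eqref{NS}, the exponent $\gamma=1$ means that $u_0$ is smaller than an absolute constant, however large $A$ is. Unbounded streamwise directions have been studied in two dimensions, where there is no lift-up \cite{AB,LLZ}. We know of no stability result for the three-dimensional Couette flow in \eqref{NS} with $\gamma<1$.

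Our main result is that for localized perturbations in $\rr^3$ one can go down to $\gamma=2/3$, up to a logarithm.

\begin{thm}[{\bf Navier--Stokes + Couette flow}]\label{T:NS}
There are absolute constants $\varepsilon_0,C>0$ with the following property. If $A\geq2$ and
\begin{equation}\label{size}
K:=\|u_0\|_*+\int_0^\infty\|f(t)\|_*\,dt\ \leq\ \varepsilon_0\frac{A^{1/3}}{\log A},
\end{equation}
then \eqref{NS} has a global smooth solution, with $u\in C([0,\infty);H^s)$ for all $s$. It is unique in $C([0,T];H^2)$ for each $T$. Moreover, $\|u(t)\|_\infty\to0$ as $t\to\infty$, and
\begin{equation}\label{ubounds}
\sup_{t\geq0}\|u\|_\infty\leq CK\log A,\qquad
\sup_{t\geq0}\|(u_2,u_3,\Delta u_2)\|_\infty\leq CK,\qquad
\int_0^\infty\|u_2\|_\infty\,dt\leq CK\frac{\log A}{A}.
\end{equation}
\end{thm}

So \emph{every} Schwartz velocity and \emph{every} smooth compactly supported force, including those that cause blow-up when $A=0$, give a global smooth solution once $A$ is at least of order $K^3\log^3(2+K)$ and $A\ge 2$.

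The mechanism is the following. At streamwise frequency $\xi$, with the other frequencies of order one, lift-up amplifies the velocity by a factor $(|\xi|+\nu)^{-1}$. A periodic perturbation can put all of its amplitude at $\xi=0$ and gain a factor $\nu^{-1}$. A localized one has a bounded Fourier transform, so it gains only
\[
\int_{-1}^1\frac{d\xi}{|\xi|+\nu}\approx\log\frac1\nu.
\]
In physical space, the streaks become long rather than strong. For the linearized inviscid equations this picture goes back to Landahl \cite{La}. Our task is to show that it survives the nonlinearity, for all time.

\subsection{The Patlak--Keller--Segel--Navier--Stokes System}
Suppression of chemotactic blow-up by prescribed flows began with Kiselev and Xu \cite{KX}; see also \cite{BH,IXZ,HTZ}, and \cite{DSW} for Couette flow on $\rr^3$. If the flow solves the Navier--Stokes equations and is forced by the cells, then suppression near Couette flow is known in two dimensions \cite{ZZZ,He,CWY}.

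In three dimensions, \eqref{system} can blow up when $A=0$ \cite{LZ}. Cui, Wang, and Wang \cite{CWW} obtained global solutions near Couette flow on $\TT\times\rr\times\TT$ for a closely related system, assuming that the mass is below $\frac{24}5\pi^2$ and that $\|u_0\|_{H^2}\lesssim A^{-\epsilon}$ with $\epsilon>\frac13$. They single out lift-up as an obstacle to larger velocities. The mass bound was later raised to $16\pi^2$, still under a smallness condition on the velocity \cite{CWWW}. On $\rr^3$ neither restriction is needed.

\begin{thm}[{\bf PKS--Navier--Stokes + Couette flow}]\label{T:PKS}
Let $\|n_0\|_*$ be added to $K$ in \eqref{size}. Then Theorem \ref{T:NS} holds for the system \eqref{system} with initial data $(Ax_2e_1+u_0,n_0)$, with constants that depend only on $|g|$. The density has the same regularity as $u$, it satisfies $\|n(t)\|_\infty\to0$ as $t\to\infty$, and
\begin{equation}\label{nbounds}
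\sup_{t\geq0}\|n\|_\infty\leq CK,\qquad\int_0^\infty\|n\|_\infty\,dt\leq CKA^{-2/3}.
\end{equation}
\end{thm}

\noindent{\bf Remark.} Our data are smoother than those in \cite{WZ}, and their localization is essential to the proof. The power $2/3$ cannot be improved in our nonlinear estimate (see the end of Section \ref{S:nonlinear}), but we do not prove instability for larger data.

\medskip
The proof takes place in Fourier space and starts from Kelvin's explicit solution of the linearized problem \cite{Ke}. Our space--time norm records viscous dissipation, enhanced dissipation, and inviscid damping, as do the $L^2$ norms in \cite{CLWZ,WZ}. However, it uses $L^1$ in time and in the cross-stream frequency, in the spirit of Lei and Lin \cite{LL}, and a weighted supremum in the two remaining frequencies. The supremum retains the localization of the data. The main point is that this norm, with the right lift-up weight, is closed under the nonlinearity.

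Section \ref{S:linear} treats the linearized problem. Section \ref{S:nonlinear} contains the nonlinear estimate and the proofs of both theorems. Higher regularity and uniqueness are left to the appendix.

\section{Estimates on the Linear Evolution}\label{S:linear}

Theorem \ref{T:NS} is the case $n_0=0$, $g=0$ of Theorem \ref{T:PKS}, so we work with the full system. Let $\nu:=A^{-1}\in(0,\frac12]$ and
\[
v(t,x):=\nu u(\nu t,x),\qquad\rho(t,x):=\nu n(\nu t,x),\qquad\varphi(t,x):=\nu^2f(\nu t,x).
\]
Then \eqref{system} becomes
\begin{equation}\label{rescaled}
\begin{aligned}
\pa_tv+x_2\pa_1v+v_2e_1+\na p-\nu\Delta v&=\nu\rho g+F,\qquad\na\cdot v=0,\\
\pa_t\rho+x_2\pa_1\rho-\nu\Delta\rho&=G,
\end{aligned}
\end{equation}
with
\begin{equation}\label{FG}
F=\varphi-\na\cdot(v\otimes v),\qquad G=-\na\cdot\big(\rho v+\rho\na(-\Delta)^{-1}\rho\big).
\end{equation}
The size of the data is now $\delta:=\|v_0\|_*+\|\rho_0\|_*+\int_0^\infty\|\varphi\|_*dt=\nu K$. In this section $F$ and $G$ are regarded as given. Constants in $\lesssim$ depend only on $|g|$.

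\subsection{Fourier Variables}
We normalize the Fourier transform so that products become convolutions and $\|\psi\|_\infty\leq\|\wh\psi\|_{L^1}$. Write
\[
k=(\xi,\la,\zeta),\qquad\ka:=(\xi,\zeta),\qquad h:=|\ka|,\qquad\theta:=\frac{(\xi,0,\zeta)}h,\qquad\theta^\perp:=\frac{(\zeta,0,-\xi)}h,
\]
so that $k=h\theta+\la e_2$. Let $\cD:=\pa_t-\xi\pa_\la+\nu|k|^2$, and let $\mathbb P$ be the orthogonal projection onto $k^\perp$. After the pressure is eliminated, \eqref{rescaled} reads
\begin{equation}\label{Fourier}
\cD\wh v+\Big(e_1-\frac{2\xi k}{|k|^2}\Big)\wh v_2=\mathbb P(\nu\wh\rho g+\wh F),\qquad\cD\wh\rho=\wh G.
\end{equation}
Since $k\cdot\wh v=0$, we can write
\begin{equation}\label{decomp}
\wh v=b\,\theta^\perp+\frac Q{|k|^2}(he_2-\la\theta),\qquad b:=\theta^\perp\cdot\wh v,\qquad Q:=\frac{|k|^2}h\wh v_2.
\end{equation}
These are the classical Orr--Sommerfeld and Squire unknowns, divided by $h$. Note that $|b|\leq|\wh v|$ and $|Q|\leq|k||\wh v|$. Using $(\pa_t-\xi\pa_\la)|k|^2=-2\xi\la$, we obtain from \eqref{Fourier} that
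\begin{equation}\label{Qb}
\cD Q=(he_2-\la\theta)\cdot(\nu\wh\rho g+\wh F),\qquad
\cD b=-\frac\zeta h\wh v_2+\theta^\perp\cdot(\nu\wh\rho g+\wh F).
\end{equation}
The term $-\frac\zeta h\wh v_2$ is the lift-up effect.

The operator $\cD$ does not mix different $\ka$. To each $\ka\neq0$ we attach the scales
\begin{equation}\label{scales}
m:=\max\big\{h,(|\xi|/\nu)^{1/3}\big\},\qquad\si:=\min\{\nu m^3,m\},\qquad\tau:=\frac\si{m^2},\qquad M:=m+|\la|.
\end{equation}
Only $M$ depends on $\la$. Informally, a mode lives for a time $(\nu m^2)^{-1}$, reaches frequencies of order $m$, and has $b$ at most of order $Q/\si$. Directly from the definitions,
\begin{equation}\label{facts}
|\xi|\leq\si\leq h,\qquad|k|\leq M,\qquad\tau=\min\{\nu m,m^{-1}\}\leq\nu^{1/2},\qquad \nu m^2>1\ \Rightarrow\ m=h.
\end{equation}
Also, both $\si$ and $\si/m=\min\{\nu m^2,1\}$ are nondecreasing functions of $m$.

The next inequality is where the unbounded streamwise direction is used. If $D\subset\rr^2$ is any disc of radius $2R$, then
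\begin{equation}\label{spreading}
\int_{D\cap\{h\geq R\}}\frac{d\ka}\si\lesssim R\Big(\log\frac1\nu+|\log R|\Big).
\end{equation}
Indeed, $\si\geq\max\{|\xi|,\nu\min\{R,1\}^3\}$ on this set, and we integrate first in $\xi$.

\subsection{The Passive Scalar Equation}
For a function $\psi(t,k)$, define the following functions of $\ka$:
\[
[\psi]_r:=\Big\|\int_\rr|\psi|\,d\la\Big\|_{L^r_t(0,\infty)},\qquad
X[\psi]:=[\psi]_\infty+\nu\big[M^2\psi\big]_1+\nu m^3\Big[\frac h{|k|^2}\psi\Big]_1.
\]
Since $M\geq m$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{interp}
[M^j\psi]_r\leq m^j(\nu m^2)^{-1/r}X[\psi]\qquad\text{for }r\in\{1,2,\infty\}\text{ and }0\leq j\leq2/r.
\end{equation}

\begin{lem}\label{L:scalar}
Let $\cD\psi=J$ and $\psi(0)=\psi_0$. For $j\in\{-1,0,2\}$ and each $\ka\neq0$,
\[
X[M^j\psi]\lesssim\int_\rr M^j|\psi_0|\,d\la+[M^jJ]_1.
\]
If the right-hand side is finite, then $\int_\rr M^j|\psi(t)|\,d\la\to0$ as $t\to\infty$.
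\end{lem}

\begin{proof}
Along a characteristic $\la(t)=\la_0-\xi t$, solutions of $\cD\psi=0$ are multiplied by $E(t):=\exp(-\nu\int_0^t|k(s)|^2ds)$. We have
\begin{equation}\label{kelvin}
\int_0^t|k(s)|^2ds=t\Big(h^2+\la_0^2-\la_0\xi t+\frac{\xi^2t^2}3\Big)\gtrsim t(h^2+\la_0^2+\xi^2t^2).
\end{equation}
Put $z:=\nu m^2t$. Either $m=h$ and $\nu h^2t=z$, or $|\xi|=\nu m^3$ and $\nu\xi^2t^3=z^3\geq z-1$. In both cases $E(t)\lesssim e^{-2c_1\nu M(0)^2t}$, with an absolute constant $c_1>0$.

Next, $|\xi|t\leq mz$, so the ratio $M(t)/M(0)$ lies between $(1+z)^{-1}$ and $1+z$. As $z\leq\nu M(0)^2t$, it follows that
\begin{equation}\label{E}
\Big(\frac{M(t)}{M(0)}\Big)^iE(t)\lesssim e^{-c_1\nu M(0)^2t}\qquad\text{for }-1\leq i\leq4.
\end{equation}
Hence $\sup_tM(t)^jE(t)$ and $\nu\int_0^\infty M(t)^{j+2}E(t)\,dt$ are both $\lesssim M(0)^j$. For the last part of $X$ we need
\[
\nu m^3\int_0^\infty\frac h{h^2+\la(t)^2}\,e^{-c_1\nu m^2t}\,dt\lesssim1.
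\]
If $m=h$, we bound the fraction by $1/m$. Otherwise $\nu m^3=|\xi|$, and the left-hand side is at most $\int_\rr h(h^2+\la^2)^{-1}d\la=\pi$.

Integration in $\la_0$ proves the estimate for $J=0$, and Duhamel's formula and Fubini's theorem give the general case. The last claim follows from \eqref{E} by dominated convergence.
\end{proof}

\subsection{The Linearized System}
Let
\[
W(\ka):=h^{-1/2}\jb{h}^{-3}.
\]
The singularity at $h=0$ makes room for the large scales generated by the nonlinearity and by buoyancy. With essential suprema over $\ka\in\rr^2$, we define norms for divergence-free fields and for densities,
\[
\|v\|_\cV:=\sup\frac{X[Q]+X[\tau M^2b]}W,\qquad\|\rho\|_\cN:=\sup\frac{X[(1+M^{-1})\wh\rho]}W,
\]
and for the corresponding forces,
\[
\|F\|_{\cV^*}:=\sup\frac{[(he_2-\la\theta)\cdot\wh F]_1+[\tau M^2\theta^\perp\cdot\wh F]_1}W,\qquad\|G\|_{\cN^*}:=\sup\frac{[(1+M^{-1})\wh G]_1}W.
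\]

We first record what $\|v\|_\cV$ controls. Split the part of $\wh v$ orthogonal to $e_2$ as
\[
\wh v-\wh v_2e_2=v^\flat+v^\sharp,\qquad v^\sharp:=-\frac{\la Q}{|k|^2}\,\theta\,\mathbf 1_{|\la|>m},
\]
and let $\Phi:=\si|b|+|Q|$ and $\Phi^\flat:=\si|b|+|Q|\mathbf 1_{|\la|\leq m}$.

\begin{lem}\label{L:components}
We have the pointwise bounds
\begin{equation}\label{pointwise}
|\wh v|\lesssim\frac\Phi\si,\qquad|\wh v_2|+|\wh v_3|\lesssim\frac\Phi h,\qquad
|v^\flat|\lesssim\frac{\Phi^\flat}\si,\qquad|v^\flat_3|\lesssim\frac{\Phi^\flat}h,\qquad|v^\sharp|\lesssim\frac{|Q|}M.
\end{equation}
If $\|v\|_\cV\leq1$, then
\begin{gather}
X[\Phi]+X\big[(M/m)^2\Phi^\flat\big]\lesssim W,\label{Phi}\\
\big[(M/m)^3\wh v_2\big]_1\lesssim\frac{X[Q]}{\nu m^3}\leq\frac W{\nu m^3},\qquad[\wh v_2]_r\lesssim\frac W\si\quad\text{for }r\in\{1,2,\infty\}.\label{v2}
\end{gather}
\end{lem}

\begin{proof}
The bounds \eqref{pointwise} follow from \eqref{decomp} and $|\xi|\leq\si\leq h\leq|k|$. The bound \eqref{Phi} follows from $\si\leq\si(M/m)^2=\tau M^2$.

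Recall that $\wh v_2=hQ/|k|^2$. On the set $|\la|\leq m$ we have $M\leq2m$, and the first estimate in \eqref{v2} comes from the last part of $X[Q]$. On the set $|\la|>m$ we have $(M/m)^3|\wh v_2|\lesssim m^{-3}M^2|Q|$, and we use the middle part. Finally, $[\wh v_2]_\infty\leq W/h$ and $\si\leq\min\{h,\nu m^3\}$. This gives the second estimate for $r=1,\infty$, and hence for $r=2$.
\end{proof}

\begin{prop}\label{P:linear}
Solutions of \eqref{rescaled} satisfy
\[
\|v\|_\cV+\|\rho\|_\cN\lesssim\|v_0\|_*+\|\rho_0\|_*+\|F\|_{\cV^*}+\|G\|_{\cN^*}.
\]
In addition, $\|\varphi\|_{\cV^*}\lesssim\int_0^\infty\|\varphi(t)\|_*dt$.
\end{prop}

\begin{proof}
By \eqref{facts}, $|k|+\tau M^2\lesssim|k|+\si+\la^2\lesssim\jb{k}^2$. Moreover,
\[
\int_\rr\big(\jb{k}^2+M^{-1}\big)\jb{k}^{-7}d\la\lesssim\jb{h}^{-4}\log(2+h^{-1})\lesssim W.
\]
This controls the contributions of the initial data and of $\varphi$. Lemma \ref{L:scalar} with $j=0,-1$ then gives the estimate for $\rho$. The buoyancy terms in \eqref{Qb} obey
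\[
\nu[|k|\wh\rho]_1+\nu[\tau M^2\wh\rho]_1\leq\nu\big[M^2(1+M^{-1})\wh\rho\big]_1\leq W\|\rho\|_\cN,
\]
so Lemma \ref{L:scalar} with $j=0$ gives the estimate for $Q$. For $b$ we use the lemma with $j=2$. The lift-up term is admissible because, as in \eqref{v2},
\[
[\tau M^2\wh v_2]_1=\si\big[(M/m)^2\wh v_2\big]_1\lesssim\frac\si{\nu m^3}X[Q]\leq X[Q].\qedhere
\]
\end{proof}

\begin{cor}\label{C:physical}
If $\|v\|_\cV\leq1$ and $\|\rho\|_\cN\leq1$, then, with $L^1=L^1(\rr^3_k)$,
\begin{gather*}
\sup_t\|\wh v\|_{L^1}+\int_0^\infty\|\wh v_2\|_{L^1}dt\lesssim\log\frac1\nu,\qquad
\sup_t\big\|(\wh v_2,\wh v_3,|k|^2\wh v_2)\big\|_{L^1}\lesssim1,\\
\sup_t\big\|(1+|k|^{-1})\wh\rho\big\|_{L^1}\lesssim1,\qquad\int_0^\infty\|\wh\rho\|_{L^1}dt\lesssim\nu^{-1/3}.
\end{gather*}
\end{cor}

\begin{proof}
Summing \eqref{spreading} over dyadic $R$ yields $\int W\si^{-1}d\ka\lesssim\log\frac1\nu$. The functions $hW$, $W/h$, and $|\xi|^{-2/3}W$ are integrable on $\rr^2$. Now apply Lemma \ref{L:components} and \eqref{interp}, noting that $|k|^2\wh v_2=hQ$ and $\nu m^2\geq\nu^{1/3}|\xi|^{2/3}$.
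\end{proof}

\section{Suppression of Blow-up}\label{S:nonlinear}

\subsection{The Nonlinear Estimate}
Let $\ell:=\nu^{-2/3}\log\frac1\nu$. Everything rests on the fact that $\ell\ll\nu^{-1}$ in the next proposition.

\begin{prop}\label{P:bilinear}
For divergence-free $v,\wt v$ and for scalar $\rho,\wt\rho$,
\begin{align*}
\|\na\cdot(v\otimes\wt v)\|_{\cV^*}&\lesssim\ell\,\|v\|_\cV\|\wt v\|_\cV,\\
\big\|\na\cdot\big(\rho\wt v+\rho\na(-\Delta)^{-1}\wt\rho\big)\big\|_{\cN^*}&\lesssim\ell\,\|\rho\|_\cN\big(\|\wt v\|_\cV+\|\wt\rho\|_\cN\big).
\end{align*}
Here $\na\cdot(v\otimes\wt v)=\sum_j\pa_j(v_j\wt v)$.
\end{prop}

\begin{proof}
The idea is to keep track of where the large component $v_1$ appears. In the equation for $Q$ it always comes with a factor $\xi/h$, and in the equation for $b$ it is offset by the weight $\tau M^2$. The terms with the most derivatives in $x_2$ all contain $v_2$, which is damped by \eqref{v2}. Each interaction will then cost $\nu^{-2/3}$ times a single power of $1/\si$, which is integrable by \eqref{spreading}.

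We may assume that all four norms are at most $1$. Fix the output frequency $\ka$, and write the convolutions in terms of $k=k'+k''$. Primes indicate evaluation at $k'$ or $k''$, while unprimed $\xi,h,\theta,m,\tau,M$ refer to $k$. Let
\[
H:=\max\{h',h''\},\quad L:=\min\{h',h''\},\quad m_+:=\max\{m',m''\},\quad\si_+:=\max\{\si',\si''\},\quad\si_-:=\min\{\si',\si''\}.
\]
Then $\si_+$ is the value of $\si$ at $m=m_+$, and
\[
h\leq2H\leq2m_+,\qquad m\leq2m_+,\qquad M\leq M'+M'',\qquad|\xi|\leq2\si_+.
\]

\smallskip
\textbf{Step 1: Reduction to a single pair of frequencies.}
The estimates for $v$ and $\wt v$ are identical, so we use the same letters for both. Since $k=h\theta+\la e_2$, the two components of $\na\cdot(v\otimes\wt v)$ that enter the norm of $\cV^*$ are bounded by integrals in $k'$ of terms of the following four types, up to exchanging $k'$ and $k''$:
\begin{align*}
T_1&:=hM\big(|\theta\cdot\wh v'|\,|\theta\cdot\wh v''|+|\wh v_2'|\,|\wh v_2''|\big),&T_2&:=M^2|\wh v_2'|\,|\theta\cdot\wh v''|,\\
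T_3&:=\tau M^2h\,|\theta^\perp\cdot\wh v'|\,|\theta\cdot\wh v''|,&T_4&:=\tau M^3|\wh v_2'|\,|\theta^\perp\cdot\wh v''|.
\end{align*}
The first two come from the equation for $Q$, and the last two from the equation for $b$. Similarly, the density equation contributes
\[
T_5:=(M+1)|\wh\rho'|\Big(|\theta\cdot\wh v''|+|\wh v_2''|+\frac{|\wh\rho''|}{h''}\Big).
\]
We say that a term $T$ has \emph{size} $S=S(\ka',\ka'')$ if
\[
\iiint T\,d\la'd\la''dt\lesssim S\,W(\ka')W(\ka'').
\]
Such integrals will be estimated by H\"older's inequality in time, with exponents $(1,\infty)$, $(2,2)$, or $(\infty,1)$. The choice may depend on $\ka'$ and $\ka''$. We will show that each $T_i$ has size
\begin{equation}\label{Lambda}
\Lambda:=\nu^{-2/3}\Big(\frac Hh\Big)^{1/2}\frac{\jb{L}^2}{L^{1/3}\si_-}.
\end{equation}

This suffices. Indeed, $h\leq2H$ implies
\[
\Lambda\,W(\ka')W(\ka'')\lesssim\nu^{-2/3}W(\ka)\,\frac{L^{-5/6}\jb{L}^{-1}}{\si_-}.
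\]
On the set where $R\leq L<2R$, each of $\ka',\ka''$ has length at least $R$ and lies in a union of two discs of radius $2R$. So \eqref{spreading} gives
\[
\int_{\rr^2}\frac{L^{-5/6}\jb{L}^{-1}}{\si_-}\,d\ka'\lesssim\sum_{R\in2^{\mathbb Z}}R^{1/6}\jb{R}^{-1}\Big(\log\frac1\nu+|\log R|\Big)\lesssim\log\frac1\nu.
\]

\smallskip
\textbf{Step 2: Inequalities between the scales.}
Let
\[
s:=\min\Big\{1,\frac{\si_+}L\Big\},\qquad\Theta:=\Big(\frac{sH}h\Big)^{1/2},\qquad\Gamma:=\frac\Theta{\nu m_+\si_-}.
\]
We have $s^{1/2}\leq s^{1/3}\leq\nu^{1/3}m_+L^{-1/3}$ and $H/h\geq\frac12$. Therefore
\begin{equation}\label{enough}
\jb{L}\Big(\Gamma+\frac{\nu^{-1/2}}{\si_-}\Big)\lesssim\Lambda.
\end{equation}

Next, let $a':=\frac{|\xi|}{h\si'}+\frac1{h'}$, and define $a''$ in the same way. Since $\theta$ is the direction of the \emph{output} frequency, \eqref{pointwise} yields
\begin{equation}\label{a}
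|\theta\cdot\wh v'|+|\wh v_2'|\lesssim a'\Phi',\qquad|\theta\cdot(v^\flat)'|\lesssim a'(\Phi^\flat)',
\end{equation}
and likewise at $k''$. We claim that
\begin{equation}\label{abounds}
a'\lesssim\frac\Theta{\si'},\qquad a''\lesssim\frac\Theta{\si''},\qquad ha'a''\lesssim\frac\Theta{\si_-}.
\end{equation}
For the first bound, note that $\si'/h'\leq s\lesssim\Theta$ and $|\xi|/h\lesssim\min\{1,(\si_+/h)^{1/2}\}\lesssim\Theta$. The second is symmetric. For the third, assume that $h'=H$. Then $ha'=|\xi|/\si'+h/H\lesssim\si_+/\si'$, and we multiply by the second bound and use $\si'\si''=\si_+\si_-$.

Since $\si/m$ is nondecreasing in $m$, we also have
\begin{equation}\label{cross}
\min\{m'\si'',m''\si'\}\geq m_+\si_-.
\end{equation}

Finally, we claim that
\begin{equation}\label{tau}
\tau\lesssim\jb{L}\frac{\si_+}{m_+^2}.
\end{equation}
If $\nu m_+^2\leq1$, then $\tau\leq\nu m\leq2\nu m_+=2\si_+/m_+^2$. Otherwise \eqref{facts} shows that $m_+=H$ and $\si_+/m_+^2=1/H$. If in addition $h\geq H/2$, then $\tau\leq1/h\leq2/H$. If instead $h<H/2$, then $L>H/2$, and $\tau\leq1\leq2L/H$. This proves \eqref{tau}.

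\smallskip
\textbf{Step 3: The terms $T_1$, $T_3$, and $T_5$.}
Let $\Psi_1,\Psi_2\geq0$ satisfy $X[\Psi_i]\lesssim W$. By \eqref{interp}, the product $M'\Psi_1'\Psi_2''$ has size $(\nu m')^{-1}$ if we use the exponents $(1,\infty)$, and size $(\nu m'')^{-1}$ if we use $(2,2)$. The product $(M')^2\Psi_1'\Psi_2''$ has size $\nu^{-1}$, by the exponents $(1,\infty)$. By symmetry,
\begin{equation}\label{product}
(M'+M'')\Psi_1'\Psi_2''\ \text{ has size }\ \frac1{\nu m_+},\qquad(M'+M'')^2\Psi_1'\Psi_2''\ \text{ has size }\ \frac1\nu.
\end{equation}

By \eqref{a}, \eqref{Phi}, \eqref{product}, and \eqref{abounds}, the term $T_1$ has size
\[
\frac{ha'a''}{\nu m_+}\lesssim\Gamma.
\]
For $T_3$ we also use $|\wh v'|\lesssim\Phi'/\si'$, as well as \eqref{tau} and $h\leq2m_+$. Its size is
\[
\frac{\tau ha''}{\nu\si'}\lesssim\jb{L}\frac{\si_+}{m_+}\cdot\frac\Theta{\nu\si'\si''}=\jb{L}\Gamma.
\]
For $T_5$, let $\Psi:=(1+M^{-1})|\wh\rho|$, so that $X[\Psi]\leq W$. Then $(M+1)|\wh\rho'|\leq(M'+M'')\Psi'$ and $|\wh\rho''|/h''\leq a''\Psi''$. Hence $T_5$ has size $a''/(\nu m_+)\lesssim\Gamma$.

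\smallskip
\textbf{Step 4: The term $T_2$.}
As $\theta\cdot e_2=0$, we have
\[
T_2\lesssim(M')^2|\wh v_2'|\,|\theta\cdot\wh v''|+|\wh v_2'|\,(M'')^2|\theta\cdot(v^\flat)''|+|\wh v_2'|\,(M'')^2|(v^\sharp)''|.
\]
For the first piece, \eqref{v2} gives $[M^2\wh v_2]_1\lesssim W/(\nu m)$. With the exponents $(1,\infty)$, and then \eqref{abounds} and \eqref{cross}, its size is
\[
\frac{a''}{\nu m'}\lesssim\frac\Theta{\nu m'\si''}\leq\Gamma.
\]
For the second piece, \eqref{Phi} gives both $[M^2\Phi^\flat]_\infty\lesssim m^2W$ and $[M^2\Phi^\flat]_1\lesssim W/\nu$, while $[\wh v_2]_1+[\wh v_2]_\infty\lesssim W/\si$. Choosing the better of the exponents $(1,\infty)$ and $(\infty,1)$, we obtain the size
\[
\frac{a''}{\si'}\min\Big\{(m'')^2,\frac1\nu\Big\}=\frac{a''\si''}{\nu m''\si'}\lesssim\frac\Theta{\nu m''\si'}\leq\Gamma.
\]
The third piece is $\lesssim|\wh v_2'|\,M''|Q''|$. Since $[MQ]_2\leq\nu^{-1/2}W$, the exponents $(2,2)$ give the size $\nu^{-1/2}/\si'$.

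\smallskip
\textbf{Step 5: The term $T_4$.}
In the same way,
\[
T_4\lesssim\tau(M')^3|\wh v_2'|\frac{\Phi''}{\si''}+\tau|\wh v_2'|\,(M'')^3\frac{(\Phi^\flat)''}{\si''}+\tau|\wh v_2'|\,(M'')^2|Q''|.
\]
We have $[M^3\wh v_2]_1\lesssim W/\nu$ and $[M^2Q]_1\leq W/\nu$. With the exponents $(1,\infty)$ and $(\infty,1)$, respectively, the first and third pieces have size $\tau/(\nu\si_-)\leq\nu^{-1/2}/\si_-$.

For the second piece, \eqref{Phi} and \eqref{interp} give $[M^3\Phi^\flat]_2\lesssim\nu^{-1/2}m^2W$. By the exponents $(2,2)$ and \eqref{tau}, its size is
\[
\frac{\tau\,\nu^{-1/2}(m'')^2}{\si'\si''}\lesssim\jb{L}\frac{\nu^{-1/2}\si_+}{\si'\si''}=\jb{L}\frac{\nu^{-1/2}}{\si_-}.
\]

In view of \eqref{enough}, all five terms have size $\Lambda$, and the proof is complete.
\end{proof}

\subsection{Global Solutions}

\begin{proof}[Proof of Theorems \ref{T:NS} and \ref{T:PKS}]
Consider the Banach space of pairs $Z=(v,\rho)$ of real functions with $\na\cdot v=0$ and finite norm $\|Z\|:=\|v\|_\cV+\|\rho\|_\cN$. Duhamel's formula for \eqref{rescaled}--\eqref{FG} has the form
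\[
Z=Z^0+B(Z,Z).
\]
Here $Z^0$ solves \eqref{rescaled} with the given initial data and with $F=\varphi$, $G=0$. The bilinear map $B$ solves \eqref{rescaled} with zero initial data and with the quadratic terms of \eqref{FG} as forces. By Propositions \ref{P:linear} and \ref{P:bilinear},
\[
\|Z^0\|\leq C_1\delta,\qquad\|B(Z,\wt Z)\|\leq C_1\ell\,\|Z\|\,\|\wt Z\|,
\]
with $C_1$ depending only on $|g|$. Hypothesis \eqref{size} says that $\delta\ell=KA^{-1/3}\log A\leq\varepsilon_0$. If $\varepsilon_0:=(8C_1^2)^{-1}$, then $Z\mapsto Z^0+B(Z,Z)$ is a contraction of the ball of radius $2C_1\delta$. Its iterates $Z^j$, starting from $Z^0$, converge to a solution $Z$ that is defined for all $t\geq0$ and satisfies $\|Z\|\leq2C_1\nu K$. By Lemma \ref{L:regularity} below, this solution is smooth and unique.

Corollary \ref{C:physical} now yields \eqref{ubounds} and \eqref{nbounds}, once we recall that $(u,n)(t)=\nu^{-1}(v,\rho)(t/\nu)$.

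It remains to prove decay. For almost every $\ka$, the right-hand sides of the equations for $Q$, $b$, and $\wh\rho$ satisfy the hypothesis of Lemma \ref{L:scalar}, as we saw in the proof of Proposition \ref{P:linear}. Hence $\int_\rr(|\wh v|+|\wh\rho|)\,d\la\to0$ as $t\to\infty$. This quantity is bounded by a multiple of the integrable function $W(1+\si^{-1})$. Dominated convergence then shows that $\|v(t)\|_\infty+\|\rho(t)\|_\infty\to0$.
\end{proof}

\noindent{\bf Remark.} The power $\nu^{-2/3}$ in Proposition \ref{P:bilinear} is attained. Take $\rho=0$ and $\wh v_0=b_0\theta^\perp$, where $b_0$ is a smooth function of amplitude $\delta$, supported in small balls around $\pm(1,0,0)$ and $\pm(1,0,1)$ and nonnegative on the two balls with $\xi>0$. The linear solution has $Q=0$, and $b$ is transported along characteristics with damping of order one up to time $\nu^{-1/3}$. Near $\ka=(2,1)$, the nonlinear forcing of $Q$ along a characteristic then has constant phase and magnitude comparable to $\delta^2t$ for $1\leq t\leq\nu^{-1/3}$. So the second iterate has $Q\approx\delta^2\nu^{-2/3}$ on a set of frequencies of fixed measure.

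\appendix
\section{Regularity and Uniqueness}

\begin{lem}\label{L:regularity}
The solution $Z$ constructed above belongs to $C([0,\infty);H^s)$ for all $s$ and is smooth. For each $T$, it is the only solution in $C([0,T];H^2)$ with the given data.
\end{lem}

\begin{proof}
Fix $T$ and $s\geq1$. In this proof, constants may depend on $T$, $s$, $\nu$, $g$, and the data. Let $\mathcal T_t$ be the solution operator of \eqref{rescaled} with $F=G=0$. The zeroth order coefficients in \eqref{Fourier} are bounded, and \eqref{kelvin} also holds with $\la(t)$ in place of $\la_0$. Therefore
\[
|\wh{\mathcal T_tY}(k)|\leq Ce^{-c_2\nu t|k|^2}|\wh Y(\xi,\la+\xi t,\zeta)|\qquad\text{for }0\leq t\leq T,
\]
with some $c_2>0$. So $\mathcal T_t$ is bounded and strongly continuous on $H^s$, and it maps $H^{s-1}$ to $H^s$ with norm at most $Ct^{-1/2}$, for every real $s$.

Since $\jb{k}^s\leq C(|k'|^s+\jb{k''}^s)$, Young's inequality gives
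\[
\|\psi_1\psi_2\|_{H^s}\leq C\big(\||k|^s\wh\psi_1\|_{L^2}\|\wh\psi_2\|_{L^1}+\|\wh\psi_1\|_{L^1}\|\psi_2\|_{H^s}\big).
\]
We use this with $\psi_1$ equal to $v$ or to $\na(-\Delta)^{-1}\rho$. In the latter case, $|k|^s|\wh\psi_1|\leq\jb{k}^s|\wh\rho|$. By Corollary \ref{C:physical}, the $L^1$ norms that appear are bounded along the iterates $Z^j$, uniformly in $j$ and $t$. Thus
\[
\|Z^{j+1}(t)\|_{H^s}\leq C+C\int_0^t(t-r)^{-1/2}\|Z^j(r)\|_{H^s}\,dr\qquad\text{for }t\leq T,
\]
with $C$ independent of $j$. Choose $\beta$ so that $C\int_0^\infty r^{-1/2}e^{-\beta r}dr\leq\frac12$. By induction, $\sup_{t\leq T}e^{-\beta t}\|Z^j(t)\|_{H^s}$ is bounded uniformly in $j$.

The Fourier transforms of the iterates converge in $L^\infty_tL^1_k$, so $Z\in L^\infty([0,T];H^s)$. Duhamel's formula now gives continuity in time, and the equations give smoothness in $(t,x)$.

Finally, if $(v,\rho)\in H^2$, then $v$ and $\na(-\Delta)^{-1}\rho$ are bounded and $\rho\in L^3$. We also have $\|\na(-\Delta)^{-1}\psi\|_{L^6}\leq C\|\psi\|_{L^2}$. Hence two solutions $Z,\wt Z\in C([0,T];H^2)$ with the same data satisfy
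\[
\|Z(t)-\wt Z(t)\|_{L^2}\leq C\int_0^t(t-r)^{-1/2}\|Z(r)-\wt Z(r)\|_{L^2}\,dr,
\]
and so they coincide.
\end{proof}

\end{document}
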